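# Logarithmic terms and analytic torsion for the $\bar\partial$-Neumann problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Hermitian manifold of complex dimension $n$ with boundary, the heat trace of the $\bar\partial$-Neumann Laplacian has, under condition $Z(q)$, an expansion due to Beals and Stanton in which every power of $t^{1/2}$ after the first may carry a logarithm. A logarithm at the power zero obstructs the definition of the zeta determinant. We give a formula for all the logarithmic coefficients, show that they vanish at the non-integer powers, and compute the first one. For a strictly pseudoconvex boundary and $n\ge3$, the zeta function in each degree $1\le q\le n-1$ has a pole at the origin for generic metrics. These poles cancel in the Ray–Singer combination for every Hermitian metric, so holomorphic analytic torsion exists for all compact strictly pseudoconvex manifolds. The proofs rest on a factorization of the associated boundary operator, which reduces the logarithmic terms to the tangential Cauchy–Riemann complex with a pseudodifferential inner product.

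## Introduction

Let $X$ be the closure of a relatively compact domain with smooth boundary $Y\ne\emptyset$ in a complex manifold of dimension $n\ge2$. Let $g$ be a Hermitian metric and $E$ a holomorphic Hermitian vector bundle. Denote by $\Delta_q$ the realization of $\Delta=2(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)$ on $E$-valued $(0,q)$-forms under the $\bar\partial$-Neumann conditions, cf. [FK72]. This is the Dirichlet problem for $q=n$, and it is non-elliptic for $q<n$.

Assume condition $Z(q)$: at each point of $Y$, the Levi form has at least $n-q$ positive or at least $q+1$ negative eigenvalues. The leading eigenvalue asymptotics were studied by Métivier [M81], and Beals and Stanton [BS87], [BS88] obtained for $(p,q)$-forms an expansion
$$
\operatorname{Tr}e^{-t\Delta_q}\sim t^{-n}\Bigl(c_0+\sum_{j\ge1}(c_j+c_j'\log t)\,t^{j/2}\Bigr)\quad\text{for }t\to0+.\tag{0.1}
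$$
There are no logarithms in the corresponding expansion for the Kohn Laplacian on the boundary [BGS84]. A different limit, for high powers of a line bundle, was recently treated by Hsiao, Marinescu and Zhu [HMZ26].

The term $c'_{2n}\log t$ corresponds to a pole at $s=0$ of $\zeta_q(s)=\operatorname{Tr}\Delta_q^{-s}$ (zero eigenvalues omitted). It therefore stands in the way of defining the holomorphic torsion of Ray and Singer [RS73],
$$
\exp\bigl(\tfrac12\zeta_{\rm tor}'(0)\bigr),\qquad \zeta_{\rm tor}(s)=\sum_{q=1}^n(-1)^q\,q\,\zeta_q(s).\tag{0.2}
$$
No such difficulty arises for the de Rham complex, whose boundary conditions are elliptic, cf. [BM06]. To our knowledge it has not been determined which of the $c_j'$ really occur, nor whether (0.2) makes sense. We prove the following.

1) Under $Z(q)$, the logarithmic part of (0.1) is $\sum_{k\ge1-n}b_k(q)t^k\log t$ with $k$ an *integer*. All the $b_k(q)$ are given by one residue formula, and
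$$
b_{1-n}(q)=\frac{\operatorname{rk}E}{2(4\pi)^n}\binom{n-1}q\int_Y\operatorname{tr}_H\mathrm{II}\;dv_Y.\tag{0.3}
$$
Here $\operatorname{tr}_H\mathrm{II}$ is the trace of the second fundamental form over the complex tangent space. It is positive when $g$ is Kähler and $Y$ is strictly pseudoconvex. (Theorem 4.3.)

2) When $Y$ is strictly pseudoconvex, $\zeta_{\rm tor}$ is holomorphic at $0$ for *every* $g$ and $E$, so the torsion (0.2) exists. For $n=2$, each $\zeta_q$ with $q\ge1$ is holomorphic at $0$. (Theorem 5.3.)

3) When $Y$ is strictly pseudoconvex and $n\ge3$, each of $\zeta_1,\dots,\zeta_{n-1}$ has a pole at $0$ for an open dense set of metrics $g$. (Theorem 6.2, which also treats the other $b_k$.)

Section 1 recalls the reduction to the boundary, used for this problem by Greiner and Stein [GrS77] and in [BS87]. Sections 2 and 3 give the factorization and the traces applied to it. In Section 4 we rederive (0.1), since we need to see where the logarithms arise. The parametrix there follows the two-step scheme of Boutet de Monvel [B74], on a compactification of the kind introduced by Epstein and Melrose [EM]. Two devices are adapted from Grubb's treatment of spectral boundary conditions [G03]: the removal of logarithms by parity, and the use of perturbations vanishing to high order at $Y$. The last step towards 2) uses Wodzicki's theorem on projections; it is akin to the vanishing of the logarithmic trace of the Szegő projector [B06].

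## 1. Reduction to the boundary

Let $\rho$ be the distance to $Y$. On $Y$, set $T=-J\partial_\rho$, $H=TY\cap JTY$ and $\mathrm{II}=-\frac12\partial_\rho g$. We normalize the Levi form by $L(v)=-2g([v,Jv],T)$ for $v\in H$, and denote its eigenvalues by $\ell_1,\dots,\ell_{n-1}$. In the Kähler case, $L(v)=2\mathrm{II}(v,v)+2\mathrm{II}(Jv,Jv)$.

Let $\Lambda^q$ be the bundle of $E$-valued $(0,q)$-forms. Then $\Lambda^q|_Y=V^q\oplus(\bar\omega\wedge V^{q-1})$, where $V^q$ consists of the tangential forms and $\bar\omega=-\sqrt2\,\bar\partial\rho$. We write $u|_Y=\gamma u+\bar\omega\wedge\gamma_\perp u$.

Put $d_X=\sqrt2\,\bar\partial$ and $d=\sqrt2\,\bar\partial_b$, with formal adjoints $\delta_X$ and $d^*$, and put $\Delta_b=dd^*+d^*d$. Then
$$
(d_Xu,v)-(u,\delta_Xv)=(\gamma u,\gamma_\perp v)_Y,\qquad \gamma d_X=d\gamma,\qquad\gamma_\perp\delta_X=-d^*\gamma_\perp.\tag{1.1}
$$
The $\bar\partial$-Neumann conditions are $\gamma_\perp u=0$, $\gamma_\perp d_Xu=0$. When $\gamma_\perp u=\gamma_\perp v=0$, (1.1) gives
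$$
(\Delta u,v)-(u,\Delta v)=(\gamma u,\gamma_\perp d_Xv)_Y-(\gamma_\perp d_Xu,\gamma v)_Y.\tag{1.2}
$$

Fix a connection on each $V^q$. We use only charts $x=(x_0,x')$ on $Y$ with $T=\partial_{x_0}$, and frames that are parallel along $T$. The operator $D=-i\nabla_T$ then has the full symbol $\tau=\xi_0$. Symbols that are functions of $\tau$ alone are unchanged under the permitted changes of chart and frame. Let $\eta_j=\xi(X_j)$, where $X_1,\dots,X_{2n-2}$ is an orthonormal frame of $H$. Thus $|\xi|^2=|\eta|^2+\tau^2$ and $dx\,d\xi=dv_Y\,d\eta\,d\tau$.

Near $Y$ we identify $\Lambda^q$ with the pull-back of $\Lambda^q|_Y$. Up to terms of order at most one, $\Delta$ is the sum of $-\partial_\rho^2$ and a tangential operator with scalar principal symbol $|\xi|^2+2\rho\,\mathrm{II}(\xi,\xi)+O(\rho^2)$. Moreover, there is a morphism $S$ such that
$$
\gamma_\perp d_Xu=-\gamma\partial_\rho u-(D+S)\gamma u\quad\text{when }\gamma_\perp u=0.\tag{1.3}
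$$

Let $\lambda=e^{i\theta}\mu^2$, with $\mu$ real and $|\theta|<\pi$ fixed, and let $\kappa=(|\xi|^2+\lambda)^{1/2}$. Write $R_\lambda=(\Delta_q+\lambda)^{-1}$, and $R^D_\lambda$ for the Dirichlet resolvent. Let $u=K_\lambda f$ solve $(\Delta+\lambda)u=0$, $\gamma u=f$, $\gamma_\perp u=0$, and set
$$
N=N_\lambda=\gamma_\perp d_XK_\lambda .
$$
The Dirichlet problem is elliptic with parameter, so $K_\lambda$ and $N_\lambda$ have symbols that are classical in $(\xi,\mu)$ jointly, cf. [G96], [G03, Sect. 2]. The homogeneous terms of $K_\lambda$ are $e^{-\rho\kappa}$ times polynomials in $\rho,\xi,\kappa^{\pm1}$. The principal symbol of $N$ is $\kappa-\tau$, which vanishes exactly on
$$
\Sigma=\{\eta=0,\ \mu=0,\ \tau>0\}.
$$

From (1.2) we get $N_{\bar\lambda}^*=N_\lambda$, $N':=\partial_\lambda N_\lambda=K_{\bar\lambda}^*K_\lambda$ and $\gamma_\perp d_XR^D_\lambda=-K^*_{\bar\lambda}$. For $\mu\neq0$, $N_\lambda$ is injective on smooth sections, since $\Delta_q\ge0$. Whenever it is also surjective, it follows that
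$$
R_\lambda-R^D_\lambda=K_\lambda N_\lambda^{-1}K^*_{\bar\lambda}.\tag{1.4}
$$

## 2. Factorization of the boundary operator

A *formal symbol* is a series $f=\sum_{j\le m}f_j$ of terms homogeneous of degree $j$ in $(\xi,\mu)$. Formal symbols are multiplied by the rule $\sum_\sigma\frac1{\sigma!}\partial_\xi^\sigma f\,D_x^\sigma f'$ and obey the usual rules for adjoints and changes of chart. We use the following algebras over the cone $\tau>0$. In each case the terms are polynomials, with coefficients smooth in $x$, in the listed quantities:

- $\mathcal A$: $\xi$ and $\tau^{-1}$;
- $\mathcal C$: $\xi$, $\tau^{-1}$ and $|\eta|^{-2}$;
- $\mathcal B_0$: $\xi$, $\tau^{-1}$, $\kappa^{\pm1}$ and $(\kappa+\tau)^{-1}$;
- $\mathcal B$: those of $\mathcal B_0$, and $(|\eta|^2+\lambda)^{-1}$.

Since $\kappa^2-\tau^2=|\eta|^2+\lambda$, the symbol $N$ is invertible in $\mathcal B$.

A *mode symbol* is a series of homogeneous terms $e^{-\rho\tau}\pi(x,\rho,\xi)$ with values in $\Lambda^q$, where $\pi$ is polynomial in $\rho,\xi,\tau^{-1}$ and $\rho$ has degree $-1$. Differential operators on $X$ act on mode symbols through their Taylor series at $\rho=0$.

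For mode symbols, or the symbol of $K_\lambda$, the product $K_1^*K_2$ is obtained by multiplying the tangential symbols and integrating over $\rho>0$, with the Taylor series of the metrics inserted. The identities (1.1) and (1.2) hold for these products, because they use only the rule for tangential adjoints and integration by parts in $\rho$.

Our constructions rest on the following model problem. Given a polynomial $\psi(\rho)$ with values in a fiber of $\Lambda^q|_Y$, and $c\in V^q$, find a polynomial $\pi$ and a vector $p\in V^q$ with
$$
-\pi''+2\tau\pi'-p=\psi,\qquad\pi(0)=0,\qquad\gamma\pi'(0)=c.\tag{2.1}
$$
There is exactly one solution: the equation gives $\pi'=p/2\tau+\sum_{i\ge0}(2\tau)^{-i-1}\psi^{(i)}$, and the last condition determines $p$.

**Proposition 2.1.** (i) *There are a mode symbol $K$ from $V^q$ to $\Lambda^q$ with principal term $e^{-\rho\tau}$, and a symbol $P=P_q\in\mathcal A$ on $V^q$ with principal term $|\eta|^2$, such that*
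$$
\Delta K=KP,\qquad\gamma K=I,\qquad\gamma_\perp K=0,\qquad\gamma_\perp d_XK=0.\tag{2.2}
$$
*Modulo polynomials in $\xi$, the term of degree $1$ in $P$ is*
$$
\tau^{-1}\bigl(\mathrm{II}(\xi,\xi)+\tfrac12D_{x_0}|\eta|^2\bigr).\tag{2.3}
$$

(ii) *Let $\tilde K$ be a mode symbol from any bundle to $\Lambda^q$, with $\gamma_\perp\tilde K=0$ and $\gamma_\perp d_X\tilde K=0$. If $\Delta\tilde K=\tilde K\tilde P$, where $\tilde P\in\mathcal A$ has principal term $|\eta|^2$, then $\tilde K=K\gamma\tilde K$.*

*Proof.* (i) Write $K=e^{-\rho\tau}(I+\sum_{j\ge1}\pi_j)$ and $P=|\eta|^2+\sum_{j\ge1}p_{2-j}$, with $\pi_j$ of degree $-j$. By (1.3), the equations (2.2) say that $(\pi_j,p_{2-j})$ solves (2.1), with data determined by the preceding terms. This defines $K$ and $P$ recursively.

For $j=1$ the data are $c=-S$ and
$$
\psi=-\rho\bigl(2\mathrm{II}(\xi,\xi)+D_{x_0}|\eta|^2\bigr)+\psi_0,
$$
with $\psi_0$ linear in $\xi$ and independent of $\rho$. The term with $D_{x_0}$ comes from the product $KP$. Solving for $p_1$ gives (2.3).

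(ii) Put $K^\flat=\tilde K-K\gamma\tilde K$ and $C=\gamma\tilde K\tilde P-P\gamma\tilde K$. Then
$$
\Delta K^\flat-K^\flat\tilde P-KC=0,\qquad K^\flat|_{\rho=0}=0,\qquad\gamma\partial_\rho K^\flat=0 .
$$
If $j$ were the largest index with $(K^\flat_j,C_{j+2})\neq0$, this pair would give a nonzero solution of (2.1) with zero data. $\square$

**Proposition 2.2.** (i) *The symbol $G=K^*K\in\mathcal A$ has principal term $(2\tau)^{-1}$, and on $V=\bigoplus_qV^q$,*
$$
P=d\delta+\delta d,\qquad\text{where }\delta=G^{-1}d^*G.\tag{2.4}
$$

(ii) *The symbol $U=K^*_{\bar\lambda}K$ is invertible in $\mathcal B_0$, with principal term $(\kappa+\tau)^{-1}$, and*
$$
N=U(P+\lambda).\tag{2.5}
$$

*Proof.* The form of the terms of $G$ and $U$ follows from $\int_0^\infty\rho^ie^{-\rho c}d\rho=i!\,c^{-i-1}$.

Proposition 2.1 (ii) applies to $d_XK$. It also applies to $\delta_XK$, since by (1.1), $\gamma_\perp\delta_XK=0$ and
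$$
\gamma_\perp d_X\delta_XK=\gamma_\perp KP+d^*\gamma_\perp d_XK=0 .
$$
Hence $d_XK=Kd$ and $\delta_XK=K\delta$ with $\delta=\gamma\delta_XK$, so that $P=d\delta+\delta d$. As $\gamma_\perp K=0$, (1.1) gives $(d_XK)^*K=K^*\delta_XK$, that is, $d^*G=G\delta$.

Finally, (1.2) applied to $K$ and $K_{\bar\lambda}$ gives $K_{\bar\lambda}^*(\Delta+\lambda)K=N^*_{\bar\lambda}$, which is (2.5). $\square$

We also need the Heisenberg model of $P$. Give the monomial $c(x)\eta^\sigma\tau^k(|\eta|^2+\lambda)^{-l}$ the *weight* $|\sigma|+2k-2l$. A $\xi$-derivative lowers the weight by at least 1, and an $x$-derivative raises it by at most 1, so upper bounds for weights add under products. A symbol in $\mathcal A$ of order $m$ has weight $\le2m$, and weight $<2m$ if its principal term vanishes at $\eta=0$.

Left multiplication by a symbol in $\mathcal A$ acts on the parts of top weight through a *model operator*. For $c(x)\tau^k$ this is ordinary multiplication. For $\eta_j$ it is
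$$
\hat\eta_j=\eta_j-i\tau\sum_lc_{jl}(x)\partial_{\eta_l},
$$
where $X_j\eta_l=c_{jl}\tau+O(\eta)$, the derivative being taken with $\xi$ fixed.

At a given point, choose an orthonormal basis $v_j,Jv_j$ diagonalizing $L$, and let $A_j$ be the model of $v_j+iJv_j$. Then $[A_j,A_l]=0$ and $[A_j,A_l^*]=\tau\ell_j\delta_{jl}$. The models of $d$ and $d^*$ are $\sum\varepsilon_jA_j$ and $\sum\iota_jA_j^*$, where $\varepsilon_j,\iota_j$ denote exterior and interior multiplication. By (2.4), $\delta-d^*$ has order $0$. Thus $P$ and $\Delta_b$ have the same model,
$$
\hat\Delta=\sum_{j=1}^{n-1}\hat\Delta_j,\qquad\hat\Delta_j=A_j^*A_j+\tau\ell_j\varepsilon_j\iota_j.\tag{2.6}
$$
It equals $\sum\hat\eta_j^2$ plus $\tau$ times a Hermitian matrix.

We have $A_j^*A_j=A_jA_j^*-\tau\ell_j\ge\tau\max(-\ell_j,0)$. On the component with multi-index $I$, $|I|=q$, it follows that
$$
\hat\Delta\ge\tau\Bigl(\sum_{j\in I}\max(\ell_j,0)+\sum_{j\notin I}\max(-\ell_j,0)\Bigr).\tag{2.7}
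$$
Condition $Z(q)$ says precisely that the right-hand side is positive for all such $I$.

## 3. Two traces on formal symbols

Expand a term $f_j$ of $f\in\mathcal B$ in powers of $\tau$ for $\tau\to+\infty$, with $x,\eta,\lambda$ fixed. Let $[f_j]$ denote the coefficient of $\tau^{-1}$. It is a finite sum
$$
[f_j]=\sum_{l\in\mathbb Z}p_l(x,\eta)(|\eta|^2+\lambda)^{-l},\tag{3.1}
$$
where $p_l$ is a homogeneous polynomial in $\eta$ of degree $j+1+2l$. Define
$$
\mathcal T(f)=(2\pi)^{1-2n}\sum_j\int_Y\int_{\mathbb R^{2n-2}}\frac1{2\pi i}\oint e^{t\lambda}\operatorname{tr}[f_j]\,d\lambda\,d\eta\,dv_Y,\tag{3.2}
$$
where the contour encircles $-|\eta|^2$. The contour integral replaces $(|\eta|^2+\lambda)^{-l}$ by $t^{l-1}e^{-t|\eta|^2}/(l-1)!$ if $l\ge1$, and by $0$ otherwise. Hence $f_j$ contributes a multiple of $t^{-n-(j+1)/2}$, and $\mathcal T(f)$ is a formal series in $t^{1/2}$.

For $f\in\mathcal C$ we define similarly
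$$
\mathcal R(f)=(2\pi)^{1-2n}\int_Y\int_{|\eta|=1}\operatorname{tr}[f_{1-2n}]\,dS(\eta)\,dv_Y .
$$
When $A,P\in\mathcal A$ and $P$ has principal term $|\eta|^2$, we write $\mathcal T(Ae^{-tP})$ for $\mathcal T(A(P+\lambda)^{-1})$.

**Lemma 3.1.** (i) *$\mathcal T$ and $\mathcal R$ are integrals of invariantly defined densities on $Y$, and they vanish on commutators.*

(ii) *$\mathcal T$ vanishes on $\mathcal B_0$, and on symbols whose terms are polynomials in $\xi$ and $(|\eta|^2+\lambda)^{-1}$.*

(iii) *$\mathcal T(f)$ contains only integer powers of $t$.*

(iv) *The coefficient of $t^{-1}$ in $\mathcal T(Ae^{-tP})$ is $\frac12\mathcal R(AP^{-1})$.*

*Proof.* (i) We argue as for the noncommutative residue [FGLS96]. A $\tau$-derivative has no term in $\tau^{-1}$, and an $\eta$-derivative is annihilated by the $\eta$-integration. So both densities vanish on $\xi$-derivatives. Their integrals also vanish on $x$-derivatives of symbols supported in a chart, because $\partial_{x_i}$ is a divergence-free vector field in the variables $(x,\eta,\tau)$, with coefficients polynomial in $(\eta,\tau)$. Now a change of chart or frame alters $\operatorname{tr}f$ by $\xi$-derivatives, and the fiber trace of a commutator is a sum of $x$- and $\xi$-derivatives.

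(ii) In the first case (3.1) is a polynomial in $\lambda$. In the second case it is zero.

(iii) For even $j$, all the $p_l$ are odd in $\eta$.

(iv) Here $j=1-2n$, so $p_l$ has degree $2l+2-2n$, and
$$
\int p_l\,\frac{t^{l-1}e^{-t|\eta|^2}}{(l-1)!}\,d\eta=\frac1{2t}\int_{|\eta|=1}p_l\,dS .
$$
Setting $\lambda=0$ in $A(P+\lambda)^{-1}$ gives $AP^{-1}$. $\square$

Let $P_u$ be a smooth family of such symbols, and let $A$ be a fixed symbol commuting with all $P_u$. Since $\mathcal T(\partial_\lambda f)=-t\,\mathcal T(f)$, (i) gives
$$
\partial_u\mathcal T(Ae^{-tP_u})=-t\,\mathcal T(A\dot P_ue^{-tP_u}).\tag{3.3}
$$

**Proposition 3.2.** *With $P=P_q$ from Proposition 2.1,*
$$
\mathcal T(N'N^{-1})=\mathcal T(e^{-tP})=-\frac{\operatorname{rk}V^q}{(4\pi)^n}\int_Y\operatorname{tr}_H\mathrm{II}\,dv_Y\;t^{1-n}+O(t^{2-n}).
$$

*Proof.* By (2.5), $N'N^{-1}=U'U^{-1}+U(P+\lambda)^{-1}U^{-1}$. The first equality follows from Lemma 3.1 (i)–(ii).

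The principal term of $(P+\lambda)^{-1}$ contributes nothing. In the next term, negative powers of $\tau$ occur only in the product of (2.3) with $-(|\eta|^2+\lambda)^{-2}$. The part containing $D_{x_0}|\eta|^2$ is the term of degree $-3$ in $\frac12[D,D^{-1}(P+\lambda)^{-1}]$, so it contributes zero. There remains
$$
-(2\pi)^{1-2n}\,t\int_Y\int\operatorname{tr}\mathrm{II}(\eta,\eta)\,e^{-t|\eta|^2}d\eta\,dv_Y,
$$
which has the stated value. $\square$

## 4. The trace expansion

In this section $0\le q\le n-1$, and $Z(q)$ is assumed.

Compactify the $(\xi,\mu)$-space over $Y$ by a sphere at infinity, with $|(\xi,\mu)|^{-1/2}$ as boundary defining function. Put $z=(\eta,\mu)$. Near the end of $\Sigma$, $(z/\tau,\tau^{-1/2})$ are fiber coordinates. Blowing up their origin gives a manifold with corners $W$. Its new face and its old face have the respective defining functions
$$
\alpha=w/\tau,\qquad\beta=\tau^{1/2}/w,\qquad\text{where }w=(|z|^2+\tau)^{1/2}.
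$$
Extend these to global defining functions, even in $\mu$, and set $S^{p,k}=\beta^{-p}\alpha^{-k}C^\infty(W)$. We record four properties.

(a) A classical symbol of order $m$ lies in $S^{2m,2m}$. It lies in $S^{2m,2m-i}$ if its principal term vanishes to order $i\le2$ on $\Sigma$.

(b) Before the blow-up, $\partial_x$ and $|(\xi,\mu)|\partial_{\xi,\mu}$ are smooth at the boundary and tangent to it. Multiplied by $\alpha$, they lift to smooth vector fields tangent to both faces. Hence
$$
\partial_x:S^{p,k}\to S^{p,k+1},\qquad\partial_{\xi,\mu}:S^{p,k}\to S^{p-2,k-1}.
$$
In particular, $S^{p,k}$ is contained in the Hörmander class $S^{\max(p,k)/2}_{1/2,1/2}$ with respect to $(\xi,\mu)$.

(c) The usual composition expansion is valid for a left factor of type $(1,0)$ and a right factor of type $(\frac12,\frac12)$ [T81, Ch. II]. For a classical symbol of order $m$ composed with a symbol in $S^{p,k}$, the $\sigma$'th term lies in $S^{2m+p-2|\sigma|,\,2m+k-|\sigma|}$. So the composed symbol lies in $S^{2m+p,2m+k}$. In view of (a), composition with $N$ maps $S^{p,k}$ into $S^{p+2,k}$.

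(d) The function $\hat\mu=\mu\alpha\beta^2$ is smooth on $W$, and it can be taken as a coordinate, together with the defining functions, where it vanishes. Hence $\partial_\lambda=(2e^{i\theta}\mu)^{-1}\partial_\mu$ maps the symbols in $S^{p,k}$ that are even in $\mu$ to even symbols in $S^{p-4,k-2}$.

**Lemma 4.1.** *For $\tau=1$, the operator $M_x=\hat\Delta+e^{i\theta}\mu^2$ is bijective on the Schwartz space $\mathcal S(\mathbb R^{2n-1}_z)\otimes V^q_x$, and its inverse depends smoothly on $x$.*

*Proof.* The operators $\hat\Delta$ and $\mu^2$ are essentially selfadjoint and act in different variables, and $\hat\Delta\ge c>0$ by (2.7). By the spectral theorem, $M^{-1}$ and $(\hat\Delta+\mu^2)M^{-1}$ are bounded in $L_2$. Hence so are $\hat\eta_jM^{-1}$ and $\mu M^{-1}$.

Let $\mathcal U_v$, $v\in\mathbb R^{4n-2}$, be the unitary phase space translations. Then $\mathcal U_vM\mathcal U_v^{-1}-M$ is a linear combination of the $\hat\eta_j$, $\mu$ and $1$, with coefficients polynomial in $v$ and vanishing at $v=0$. A Neumann series shows that $\mathcal U_vM^{-1}\mathcal U_v^{-1}$ is smooth in operator norm near $v=0$.

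Since $\mathcal S$ is the space of smooth vectors for $\mathcal U_v$, the inverse $M^{-1}$ is continuous on $\mathcal S$, locally uniformly in $x$. Smoothness in $x$ now follows from the resolvent identity. $\square$

**Proposition 4.2.** *In each chart there is an $r\in S^{-2,0}$, even in $\mu$, whose composition $N\circ r$ equals $1$ modulo $S^{-\infty,-\infty}$. The Taylor series of $r$ at $\beta=0$ is the formal inverse of $N$.*

*Proof.* Let $\chi$ be a cut-off function on $W$, supported near $\beta=0$ and equal to $1$ close to it. Since $\kappa-\tau=(|\eta|^2+\lambda)/(\kappa+\tau)$ near $\Sigma$, we have $r_0=\chi/(\kappa-\tau)\in S^{-2,0}$. By (a)–(c),
$$
N\circ(r_0e)-e\in S^{p-2,0}\quad\text{for }e\in S^{p,0}.
$$
Iteration and Borel summation at $\beta=0$ give a parametrix in $S^{-2,0}$ with error in $S^{-\infty,0}$.

Modulo $S^{-\infty,k-1}$, an element $f\in S^{-\infty,k}$ is $\tau^{k/2}F(x,z/\sqrt\tau)$ cut off to a conic neighborhood of $\Sigma$, where $F$ is an arbitrary smooth function of $x$ with values in $\mathcal S$. The factors in (2.5) are classical symbols near $\Sigma$. Moreover, $P-\Delta_b$ has order $1$ and its principal term vanishes on $\Sigma$. The computation leading to (2.6) therefore shows that the leading term of $N\circ f$ is
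$$
\tfrac12\tau^{k/2}(M_xF)(x,z/\sqrt\tau).
$$
By Lemma 4.1 we can remove the error successively for $k=0,-1,\dots$, and then sum at $\alpha=0$.

Finally we take the even part in $\mu$. The last assertion holds because $r$ is an elliptic parametrix outside $\Sigma$. $\square$

**Theorem 4.3.** *Under $Z(q)$, there is an expansion for $t\to0+$,*
$$
\operatorname{Tr}e^{-t\Delta_q}\sim\sum_{j\ge0}a_j(q)\,t^{j/2-n}+\sum_{k\in\mathbb Z,\ k\ge1-n}b_k(q)\,t^k\log t,\tag{4.1}
$$
*where*
$$
\sum_kb_k(q)\,t^k=-\tfrac12\,\mathcal T(e^{-tP_q}).\tag{4.2}
$$
*In particular, (0.3) holds. The function $\zeta_q$ is meromorphic on $\mathbb C$, and has at most a simple pole at $0$, with residue $-b_0(q)$.*

*Proof.* Patch the parametrices $r_i$ together with a partition of unity $\psi_i$. This gives a right inverse of $N_\lambda$ modulo smoothing operators that are $O(\mu^{-\infty})$ with all derivatives. So $N_\lambda$ is invertible for large $\mu$, and (1.4) applies.

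The operator $\partial_\lambda^jN^{-1}$ has order $-j$ and type $(\frac12,\frac12)$, and $\partial_\lambda^jK_\lambda$ maps $H^{-1/2-2j}(Y)$ into $L_2(X)$. For $m\ge2n$, each term in the $m$'th derivative of (1.4) is therefore trace-class and may be permuted cyclically. It follows that $\Delta_q$ has discrete spectrum, and
$$
\operatorname{Tr}(-\partial_\lambda)^m(R_\lambda-R_\lambda^D)=(2\pi)^{1-2n}\int\operatorname{tr}(-\partial_\lambda)^mf\,dx\,d\xi+O(\mu^{-\infty}),
$$
where $f=\sum\psi_i\,N'\circ r_i\in S^{-4,-2}$.

For $c>0$, integration along the ray $\arg\lambda=\theta$ gives
$$
\int\lambda^{m-s}(-\partial_\lambda)^m(c+\lambda)^{-1}d\lambda=\Gamma(m+1-s)\Gamma(s)\,c^{-s}.
$$
Let $\zeta_q^D$ be the Dirichlet zeta function. Summing over the nonzero eigenvalues, we obtain
$$
\Gamma(m+1-s)\Gamma(s)(\zeta_q-\zeta^D_q)(s)=e^{i\theta(m+1-s)}\bigl(I_\theta(s)+J_\theta(s)\bigr),\tag{4.3}
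$$
$$
I_\theta(s)=(2\pi)^{1-2n}\int_{\mu>0}2\mu^{2(m-s)+1}\operatorname{tr}(-\partial_\lambda)^mf\,dx\,d\xi\,d\mu .
$$
The term $J_\theta$ accounts for bounded $\mu$, the rapidly decreasing remainder and the nullspace. In $\operatorname{Re}s<m+1$ it has at most a simple pole at $0$, and away from $0$ it is bounded on closed vertical strips. The integral $I_\theta$ converges for $n<\operatorname{Re}s<m+1$. By positivity for $\theta=0$, so does the series for $\zeta_q$.

Since $\mu=\hat\mu\alpha^{-1}\beta^{-2}$, the integrand of $I_\theta$ is $\hat\mu^{2(m-s)+1}\alpha^{2s}\beta^{4s}$ times fixed integer powers of $\alpha,\beta$ and a smooth density on $W$. Taylor expansion in $\alpha$ and $\beta$ continues $I_\theta$ meromorphically to $\operatorname{Re}s<m+1$, with polynomial growth in vertical strips. The poles lie in $\frac12\mathbb Z$, because only integer degrees of homogeneity occur at $\beta=0$. They are at most double, and the double poles are determined by the Taylor series at the corner $\alpha=\beta=0$.

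Taking $\theta=\mp3\pi/4$ for $\pm\operatorname{Im}s>0$ in (4.3), we see from Stirling's formula that $\Gamma(s)(\zeta_q-\zeta_q^D)(s)$ decays exponentially in vertical strips. The Dirichlet heat trace has an expansion in pure powers. Mellin inversion thus gives an expansion of $\operatorname{Tr}e^{-t\Delta_q}$, in which a term $-b(s+k)^{-2}$ of $\Gamma(s)\zeta_q(s)$ corresponds to $b\,t^k\log t$.

It remains to compute the double poles. Take $\theta=0$. Near the corner we use the coordinates
$$
\alpha_1=|z|/\tau,\qquad\beta_1=\tau^{1/2}/|z|,\qquad\omega=z/|z|,
$$
and put $\omega_0=\mu/|z|$. The Taylor series at the corner is obtained by expanding first in homogeneous terms, and then expanding each of these for $\tau\to\infty$. It consists of terms $\tau^lh(x,z)$, with $h$ homogeneous of some degree $i$. With $\nu=2(m-s)+i+2n$, the fiber integral of such a term near the corner is
$$
2\int_{\omega_0>0}\omega_0^{2(m-s)+1}h(x,\omega)\,d\omega\cdot2\int_0^\epsilon\!\!\int_0^\epsilon\alpha_1^{-\nu-2l-2}\beta_1^{-2\nu-2l-2}\,\frac{d\alpha_1}{\alpha_1}\frac{d\beta_1}{\beta_1}.
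$$
A double pole requires $l=-1$ and $\nu=0$. It then lies at $s_0=m+n+i/2$, and the coefficient of $(s-s_0)^{-2}$ is
$$
\tfrac12\int_{\omega_0>0}\omega_0^{1-2n-i}h(x,\omega)\,d\omega=\tfrac12\int_{\mathbb R^{2n-2}}h(x,\eta,1)\,d\eta.\tag{4.4}
$$

The terms with $l=-1$ have $h=(-\partial_\lambda)^m\operatorname{tr}[f_j]$, where the $f_j$, $j\le-2$, are the terms of $N'N^{-1}$. Suppose that $f_j$ contributes $ct^k$ to $\mathcal T(N'N^{-1})$. Then $s_0=n+(j+1)/2=-k$.

Since $[f_j]$ has negative degree, it is the Laplace transform in $t$ of the contour integral in (3.2). So $(2\pi)^{1-2n}$ times the integral of (4.4) over $Y$ equals $\frac12c\,\Gamma(m+1+k)$. By (4.3), the coefficient of $(s+k)^{-2}$ in $\Gamma(s)\zeta_q(s)$ is $c/2$. Proposition 3.2 and Lemma 3.1 (iii) now give (4.1), (4.2) and (0.3). $\square$

## 5. Existence of the analytic torsion

A subscript $s$ will indicate that the supertrace on $V=V^{\rm even}\oplus V^{\rm odd}$ is used. Let $Q$ be multiplication by $q$ on $V^q$.

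Call $\delta\in\mathcal A$ *admissible* if it lowers the form degree by one, $\delta^2=0$, and $\delta-d^*$ has order $0$. For such $\delta$, let $\vartheta(\delta)$ be the constant term in $\mathcal T_s(Qe^{-t(d\delta+\delta d)})$. By Lemma 3.1 (ii), $\vartheta(d^*)=0$. We shall deform $d^*$ into $G^{-1}d^*G$.

**Lemma 5.1.** *For a smooth admissible family $\delta_u$,*
$$
\partial_u\vartheta(\delta_u)=-\tfrac12\mathcal R_s(h\dot\delta_u),
$$
*where $h$ is any odd element of $\mathcal C$ with $h\delta_u+\delta_uh=I$.*

*Proof.* Omit the index $u$, and let $P=d\delta+\delta d$. By (3.3) and Lemma 3.1 (iv), the derivative is $-\frac12\mathcal R_s(Q(d\dot\delta+\dot\delta d)P^{-1})$. Now $d$ commutes with $P$, and $[Q,d]=d$. This gives the formula with $h=P^{-1}d$.

The difference $e$ of two choices of $h$ anticommutes with $\delta$, and so does $\dot\delta$. Hence $e\dot\delta=\delta(he\dot\delta)+(he\dot\delta)\delta$, which is a supercommutator. $\square$

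Since $G$ has order $-1$, the deformation involves the powers $D^u$. On $\mathcal C$ we have
$$
D^ufD^{-u}=\sum_{k\ge0}\binom uk\tau^{-k}D_{x_0}^kf,\qquad[\log D,f]=\sum_{k\ge1}\frac{(-1)^{k-1}}k\,\tau^{-k}D^k_{x_0}f.\tag{5.1}
$$
The terms with $k\ge1$ are $x_0$-derivatives. After localizing $f$ by a partition of unity, we find that
$$
\mathcal R_s(D^ufD^{-u})=\mathcal R_s(f),\qquad\mathcal R_s([\log D,f])=0.\tag{5.2}
$$

We shall use Wodzicki's theorem: *the noncommutative residue of an idempotent classical pseudodifferential operator of order $0$ on a closed manifold is zero* ([W84]; see also [BL99, Lemmas 2.6–2.7]). It applies to idempotent formal symbols of order $0$ on $T^*Y\setminus0$, since these lift to idempotent operators by a Riesz projection.

**Lemma 5.2.** *With $h_0=\Delta_b^{-1}d\in\mathcal C$, one has $\mathcal R_s(h_0[\log D,d^*])=0$.*

*Proof.* Call this number $c$, and let $F=d^*+h_0$. Then $F^2=I$. By (5.2) applied to $d^*h_0$, we also have $\mathcal R_s(d^*[\log D,h_0])=c$. Terms changing the form degree have trace zero, so
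$$
2c=\mathcal R_s(F[\log D,F]).
$$
The terms of $F$ are polynomials in $\xi$ and $|\eta|^{-2}$. Thus $F$ extends to a smooth formal symbol on the whole cone $\Omega=\{\eta\ne0\}$.

We first express $c$ by the noncommutative residue, $\operatorname{res}f=(2\pi)^{1-2n}\int_{S^*Y}\operatorname{tr}f_{1-2n}$. This makes sense also when the terms of $f$ are homogeneous distributions in $\xi$, smooth in $x$. The usual proof shows that it vanishes on the commutator of such an $f$ with a symbol that is smooth near $\operatorname{supp}f$.

For $f\in\mathcal C$, define termwise on $\Omega$, with $x$ and $\eta$ fixed,
$$
\mathcal Jf=\tfrac1{2\pi i}\bigl(f(\tau-i0)-f(\tau+i0)\bigr).
$$
Let $\Theta(\tau)$ be the Heaviside function. Then $\mathcal J$ annihilates the nonnegative powers of $\tau$, and sends $\tau^{-k}$ to $(-1)^{k-1}\Theta^{(k)}/(k-1)!$. Using $|\eta|=1$ as cross-section of $\Omega$, we get $\operatorname{res}_s\mathcal Jf=\mathcal R_s(f)$.

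The map $\mathcal J$ commutes with derivatives and with multiplication by the terms of $F$. Also, (5.1) shows that $\mathcal J[\log D,F]=\sum_{k\ge1}\frac1{k!}\Theta^{(k)}D_{x_0}^kF=[\Theta,F]$. Therefore
$$
2c=\operatorname{res}_s(F[\Theta,F]).
$$

Next we replace $\Theta$ by a smooth symbol commuting with $F$. Let $\Sigma_\pm=\{\eta=0,\ \pm\tau>0\}$. Choose a classical symbol $\chi$ of order $0$ on $V^{\rm even}$, preserving the form degree, equal to $I$ near $\Sigma_+$ and to $0$ near $\Sigma_-$. Put $e=3\chi^2-2\chi^3$.

The symbol $FeF$ on $V^{\rm odd}$ extends smoothly across $\Sigma_+$ by $I$ and across $\Sigma_-$ by $0$. Moreover, $e\oplus FeF$ commutes with $F$ on $\Omega$. The difference $\Psi=\Theta-(e\oplus FeF)$ is supported in $\Omega$, and $\operatorname{res}_s\Theta=0$. As $F$ is odd,
$$
2c=\operatorname{res}_s(F\Psi F-\Psi)=-2\operatorname{res}_s\Psi=2\bigl(\operatorname{res}e-\operatorname{res}FeF\bigr).
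$$

Hence $c=\operatorname{res}\Pi$, where
$$
\Pi=\begin{pmatrix}e&\chi(1-\chi)(3-2\chi)F\\ F\chi(1-\chi)(1+2\chi)&I-FeF\end{pmatrix}.
$$
This symbol is smooth on $T^*Y\setminus0$. It is idempotent, because $e(1-e)=\chi^2(1-\chi)^2(3-2\chi)(1+2\chi)$.

The block of $F$ from $V^q$ to $V^{q'}$ has order at most $q-q'$, and the same then holds for $\Pi$. Conjugation by a diagonal symbol that is elliptic of order $q$ on $V^q$ thus turns $\Pi$ into an idempotent of order $0$ with the same residue. By Wodzicki's theorem, $c=0$. $\square$

**Theorem 5.3.** *Let $Y$ be strictly pseudoconvex. For every Hermitian metric $g$ and every holomorphic Hermitian bundle $E$,*
$$
\sum_{q=1}^{n-1}(-1)^q\,q\,b_0(q)=0.
$$
*Consequently $\zeta_{\rm tor}$ is holomorphic at $0$, and the torsion (0.2) is defined. When $n=2$, both $\zeta_1$ and $\zeta_2$ are holomorphic at $0$.*

*Proof.* Condition $Z(q)$ holds for all $q\ge1$. The function $\zeta_n$ belongs to a Dirichlet problem, so it is regular at $0$. By (2.4) and Theorem 4.3, it suffices to show that $\vartheta(G^{-1}d^*G)=0$.

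First let $\delta_u=D^ud^*D^{-u}$, $0\le u\le1$, and take $h=D^uh_0D^{-u}$ in Lemma 5.1. By (5.2) and Lemma 5.2,
$$
\partial_u\vartheta(\delta_u)=-\tfrac12\mathcal R_s(h_0[\log D,d^*])=0 .
$$
Thus $\vartheta(Dd^*D^{-1})=\vartheta(d^*)=0$.

Next let $G_u=(1-u)(2D)^{-1}+uG$. It has principal term $(2\tau)^{-1}$, so it is invertible in $\mathcal A$. The admissible family $\delta_u=G_u^{-1}d^*G_u$ joins $Dd^*D^{-1}$ to $G^{-1}d^*G$, and $\dot\delta_u=[\delta_u,B]$ with $B=G_u^{-1}\dot G_u\in\mathcal A$. Hence
$$
\mathcal R_s(h\dot\delta_u)=\mathcal R_s\bigl((h\delta_u+\delta_uh)B\bigr)=\mathcal R_s(B).
$$
This is zero, since $[B_{1-2n}]$ is a polynomial in $\eta$ that is homogeneous of the negative degree $2-2n$. $\square$

## 6. Non-vanishing under perturbations of the metric

Let $Y$ be strictly pseudoconvex, let $1\le q\le n-1$, and keep $E$ and its metric fixed. Define
$$
z_q(\ell)=\sum_{|I|=q}e^{-\sum_{j\in I}\ell_j}\prod_{j=1}^{n-1}(1-e^{-\ell_j})^{-1}=\sum_{k\ge1-n}z_{q,k}(\ell),
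$$
where $z_{q,k}$ is the part of the Laurent series at $0$ that is homogeneous of degree $k$.

Let $\varphi$ be a smooth Hermitian form on $H$ which at each point is diagonal in some eigenbasis of $L$, with eigenvalues $\varphi_j$. Extend it to a $J$-invariant symmetric tensor, supported near $Y$ and annihilating $\partial_\rho$ and $J\partial_\rho$.

**Proposition 6.1.** *Let $k\ge1-n$, $l=n+k$ and $g_u=g+u\rho^l\varphi$. Then*
$$
\partial_ub_k(q)\big|_{u=0}=\frac{l!\,\operatorname{rk}E}{2^l(4\pi)^n}\int_Y\ell_1\cdots\ell_{n-1}\sum_j\varphi_j\,\ell_j\,\partial_{\ell_j}z_{q,k}(\ell)\,dv_Y.\tag{6.1}
$$

*Proof.* The function $\rho$, the metric at $Y$, and hence $\gamma$, $\gamma_\perp$, $D$ and $d^*$, do not depend on $u$. The derivative of the $L_2$ inner product is $(\rho^l\Phi\,\cdot,\cdot)$, for a morphism $\Phi$ with $\Phi|_Y=\sum\varphi_j(1-\varepsilon_j\iota_j)$. So $\dot\delta_X=[\delta_X,\rho^l\Phi]$. Differentiating (2.2), we get
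$$
\Delta\dot K-\dot KP-K\dot P=-(d_X\dot\delta_X+\dot\delta_Xd_X)K,\qquad\dot K|_{\rho=0}=0,\qquad\gamma\partial_\rho\dot K=0 .
$$

The right-hand side has order $\le2-l$, and its term of degree $2-l$ vanishes at $\eta=0$. Indeed, at $\eta=0$ the principal parts of $d_X$ and $\delta_X$ are $-\varepsilon_{\bar\omega}(\partial_\rho+\tau)$ and $\iota_{\bar\omega}(\partial_\rho-\tau)$. The first annihilates $e^{-\rho\tau}$. The second annihilates tangential forms, and these are preserved by $\Phi|_Y$. By the unique solvability of (2.1), $\dot K$ has order $\le-l$, and its term of degree $-l$ vanishes at $\eta=0$.

Now $\dot G=\dot K^*K+K^*\dot K+K^*\rho^l\Phi K$. It follows that
$$
B=G^{-1}\dot G=l!\,(2\tau)^{-l}\,\Phi|_Y+\text{terms of weight}<-2l .
$$
By (2.4), $\dot P=d[\delta,B]+[\delta,B]d$. Since $[\iota_j,\Phi|_Y]=-\varphi_j\iota_j$, the symbol $\dot P$ has weight $\le2-2l$, with model
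$$
-l!\,(2\tau)^{-l}\sum_j\varphi_j\hat\Delta_j.\tag{6.2}
$$

By (3.3) and (4.2), $\sum_i\dot b_it^i=\frac t2\mathcal T(\dot Pe^{-tP})$. Terms of weight $w$ contribute to $\mathcal T$ only at the power $t^{-n-1-w/2}$. So $\dot b_k$ is determined by the part of $\dot P(P+\lambda)^{-1}$ of the top weight $-2l$, that is, by the models (2.6) and (6.2).

The contour integral in (3.2) turns the top weight part of $(P+\lambda)^{-1}$ into the unique formal power series in $\tau$ which solves $(\partial_t+\hat\Delta)v=0$, $v|_{t=0}=I$. After Fourier transformation in $\eta$, the $A_j^*A_j$ are commuting Landau Hamiltonians, with levels $0,\tau\ell_j,2\tau\ell_j,\dots$, each of density $\tau\ell_j/4\pi$. By Mehler's formula, $\exp(-\sum t_j\hat\Delta_j)I$ is a Gaussian in $\eta$, analytic in $\tau$ near $0$, and
$$
(2\pi)^{2-2n}\int\operatorname{tr}\Bigl(\exp\bigl(-\textstyle\sum_jt_j\hat\Delta_j\bigr)I\Bigr)d\eta=\operatorname{rk}E\,\prod_j\frac{\tau\ell_j}{4\pi}\;z_q(t_1\tau\ell_1,\dots,t_{n-1}\tau\ell_{n-1}).
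$$
When all $t_j=t$, the Taylor series of this Gaussian is $v$.

In view of (6.2), we apply $\frac t{4\pi}\,l!\,(2\tau)^{-l}\sum\varphi_j\partial_{t_j}$ to the last formula at $t_j=t$, take the coefficient of $\tau^{-1}$, and integrate over $Y$. Only $z_{q,k}$ contributes, since $-l+(n-1)+k=-1$. The result is $t^k$ times the right-hand side of (6.1). $\square$

For $l=1$, (6.1) agrees with the derivative of (0.3), since then $\partial_u\operatorname{tr}_H\mathrm{II}=-\sum\varphi_j$.

**Theorem 6.2.** *Let $Y$ be strictly pseudoconvex, $1\le q\le n-1$ and $k\ge1-n$. Assume either that $k+n$ is odd, or that $n\ge3$ and $2q\ne n-1$. Then $b_k(q)\ne0$ on an open dense set of Hermitian metrics, in the $C^\infty$ topology.*

*In particular, when $n\ge3$, all of $\zeta_1,\dots,\zeta_{n-1}$ have a pole at $0$ for an open dense set of metrics.*

*Proof.* We first show that $z_{q,k}$ is not constant. We have
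$$
\sum_qy^qz_q(\ell)=\prod_{j=1}^{n-1}\Bigl(\frac{1+y}2\coth\frac{\ell_j}2+\frac{1-y}2\Bigr).
$$
The Laurent series of $\coth$ contains exactly the odd powers $\ge-1$. So the products $\prod_{j\in I}\coth(\ell_j/2)$ for different sets $I$ have no monomials in common. For $I\neq\emptyset$, such a product contains nonconstant monomials of every degree $k\ge-|I|$ with $k\equiv|I|$ modulo 2.

If $k+n$ is odd, take $|I|=n-1$. This product occurs in $z_q$ with coefficient $2^{1-n}\binom{n-1}q\neq0$. Otherwise take $|I|=n-2\ge1$. The coefficient is then $2^{1-n}\bigl(\binom{n-2}q-\binom{n-2}{q-1}\bigr)$, which is nonzero for $2q\ne n-1$.

By (4.2), $b_k(q)$ depends continuously on $g$, so the set where it is nonzero is open. To prove density, start from any metric. After an arbitrarily small change of $g$ on $H$, we may assume that $\nabla z_{q,k}(\ell)\ne0$ at some point of $Y$.

Now choose $\varphi_j=\ell_j\partial_{\ell_j}z_{q,k}(\ell)$. This defines a smooth form $\varphi$: the function $z_{q,k}$ is a symmetric polynomial divided by $\det L$, hence a smooth invariant function of the positive matrix $L$, and $\varphi$ is $L$ times its gradient. With this choice (6.1) is positive. So $b_k(q)\ne0$ for $g_u$ when $u\ne0$ is small.

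For $k=0$ and $n\ge3$, the first assumption holds when $n$ is odd, and the second when $n$ is even. $\square$

**Remark 6.3.** The perturbations used here need not preserve the Kähler condition, and we make no claim on the individual poles within the class of Kähler metrics. Nor do we decide the cases of $(n,q,k)$ excluded in Theorem 6.2, except for $n=2$, $k=0$, where the coefficient always vanishes by Theorem 5.3.
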